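# Parity Constraints on M-convex Sets: $k$-Edge-Connected Orientations

Claude

*Autonomous unpublished manuscript*

## Abstract

The in-degree vectors of the $k$-edge-connected orientations of a graph form an M-convex set. Frank and Király asked when this set has an element whose components have prescribed parities. To our knowledge, neither a good characterization nor a polynomial algorithm was available, even for strongly connected orientations.

We give both, for every $k$ and with arbitrary in-degree bounds. A deterministic polynomial algorithm finds a $k$-edge-connected orientation with the fewest nodes of wrong parity, and a min-max theorem certifies its optimality.

The proof embeds the M-convex set in a matroid on subspaces of a binary vector space and shows that this matroid has the double circuit property. We then prove that this property, in algorithmic form, suffices to solve the parity problem without a linear representation. We also give a randomized polynomial algorithm for finding a decreasingly minimal $k$-edge-connected orientation with prescribed parities.

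**Keywords:** Graph orientation, Edge-connectivity, M-convex set, Matroid parity, Double circuit, Decreasing minimization.

## 1 Introduction

Frank and Murota [7, 8] showed that decreasingly minimal (dec-min) elements of an M-convex set have a matroidal structure and can be computed efficiently. Their leading application concerns the in-degree vectors of $k$-edge-connected orientations. We study the same M-convex set when the parity of every component is prescribed. Local exchanges then no longer suffice, and already the existence of a feasible element is a difficult question.

### 1.1 Background problems

#### 1.1.1 Orientations of graphs

Let $G=(V,E)$ be an undirected graph. An orientation is **$k$-edge-connected** if at least $k$ arcs enter every non-empty proper subset of $V$. Nash-Williams [19] proved that such an orientation exists precisely if $G$ is $2k$-edge-connected. For $T\subseteq V$, an orientation is **$T$-odd** if $T$ is the set of nodes of odd in-degree.

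The combination of parity with *rooted* connectivity is well understood. Nebeský's theorem on maximum genus [20] settles rooted connectivity. Frank, Jordán and Szigeti [5] extended it to rooted $k$-edge-connectivity, and Király and Szabó [12] treated more general intersecting supermodular requirements. Makai, Pap and Szabó [18] explained these results, and gave an algorithm, by showing that the underlying polymatroids have no non-trivial compatible double circuits.

Global $k$-edge-connectivity is a *crossing* supermodular requirement, and those results do not cover it. Frank and Király [6] characterized the graphs having a $k$-edge-connected $T$-odd orientation for *every* $T$ with $|T|+|E|$ even. They left open the problem for a given $T$, including the case $k=1$.

#### 1.1.2 Matroid parity

Finding an even element of an M-convex set is a form of the matroid parity problem, which needs exponentially many oracle calls in general [11, 15]. Lovász [14, 15] solved it for linearly represented matroids. Dress and Lovász [2] isolated the *double circuit property* as a sufficient condition for his min-max formula. Makai [17] established this property for certain count matroids obtained by Dilworth truncation.

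Lovász's algorithm intersects arbitrary subspaces of the representation. The only representations we know for our M-convex set involve indeterminates, so they do not give a deterministic algorithm directly.

### 1.2 Main goals

Call a node **wrong** in an orientation if its in-degree is even although it is in $T$, or odd although it is not in $T$.

**Theorem 1.1.** *There is a deterministic polynomial algorithm for the following problem. Given $G$, $k\ge 1$, $T\subseteq V$ and bounds $f\le g$, find an orientation with the fewest wrong nodes among the $k$-edge-connected orientations with in-degrees between $f$ and $g$. In particular, the existence of a $k$-edge-connected $T$-odd orientation can be decided in polynomial time.*

The accompanying min-max formula is Theorem 5.3. There are two main steps.

First, we realize the in-degree vectors as the bases of a polymatroid that has the double circuit property (Section 3). Its ground-set contains all subspaces of a binary vector space. The extra elements supply the kernels of double circuits.

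Second, we solve the parity problem in every polymatroid whose kernels can be computed (Sections 4 and 5). The exchange arguments of Section 4, and the idea of collecting a list of matchings, are adapted from Lovász [14, 15]; see also [21, Chapter 43]. What replaces his linear algebra is a reduction, based on the exchange property of M-convex sets, to instances in which every node can be left exposed.

Section 2 collects the preliminaries, and Section 6 returns to decreasing minimization.

### 1.3 Notation

We write $\chi_X$ for the characteristic vector of $X$, and $x(X)=\sum_{s\in X}x(s)$. An integral vector is **even** if all its components are even. The set of its odd components is $\mathrm{odd}(x)$. Distances between vectors are $\ell_1$-distances.

Graphs are loopless, have at least two nodes, and may have parallel edges. For $X\subseteq V$, let $E(X)$ be the set of edges with an end in $X$, and $i(X)$ the number of edges induced by $X$.

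## 2 Polymatroids, matchings and kernels

Let $V$ be a finite set of **nodes** and $\Pi$ a disjoint, possibly infinite, set of **points**. A **polymatroid** is an integer-valued, non-decreasing, submodular function $b$ on the finite subsets of $V\cup\Pi$, with $b(\emptyset)=0$ and $b(p)\le1$ for every point $p$.

A non-negative integral vector $x$ of finite support is **independent** if $x(X)\le b(X)$ for all $X$. The **bases** are the independent vectors on $V$ with $x(V)=b(V)$. They form an M-convex set.

We view $x$ as a set containing $x(s)$ indistinguishable copies of each $s$. The independent vectors then form a matroid, and we speak of circuits and nullity accordingly. An independent $x$ **exposes** $s$ if $x+\chi_s$ is independent, and **spans** $s$ otherwise. Let $\mathrm{sp}(x)$ be the set of spanned elements. A dependent vector spans what its maximal independent subvectors span.

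We use four standard facts.

* **(M1)** If $x,y$ are independent and $y$ has the larger component-sum, then $x$ exposes some $s$ with $y(s)>x(s)$.
* **(M2)** A vector of nullity one contains a unique circuit. This circuit includes all the vector's copies of each element of its support, and it spans each such element.
* **(M3)** Let $x,y$ be independent, and let $x$ expose $s$. The vector equal to $y$ on $\mathrm{sp}(x)$ and to $x+\chi_s$ elsewhere is independent. This holds because $x$ restricted to $\mathrm{sp}(x)$ already spans $\mathrm{sp}(x)$.
* **(M4)** In a matroid, the union $D$ of the circuits in a set of nullity two has a partition into classes $D_1,\dots,D_d$, $d\ge2$, such that these circuits are exactly the sets $D-D_i$ (see [2, 15]).

A vector $w$ on $V$ is a **double circuit with $d$ classes** if it has nullity two and its support has a partition into $d$ classes such that the circuits in $w$ are exactly the vectors obtained by setting one class to zero. A **kernel** of $w$ is a point $p$ with $b(p)=1$ that is spanned by each of these circuits.

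Fact (M4) and the symmetry of copies give the following dichotomy.

* **(M5)** If $w$ on $V$ has nullity two, then either $w-2\chi_a$ is independent for some node $a$, or the union of the circuits of $w$ is a double circuit that agrees with $w$ on its support.

Indeed, the first case occurs if two copies of $a$ lie in different classes.

For an independent set $Z$ of points, the **contraction** $b/Z$ is given by $(b/Z)(X)=b(X\cup Z)-|Z|$. We say that $b$ has the **kernel property** if, for every such $Z$, every double circuit of $b/Z$ with at least three classes has a kernel in $b/Z$. This is the double circuit property of [2] in the form we need.

Our algorithms access $b$ through an independence oracle and an oracle returning kernels. In this setting, "polynomial" means polynomial in $|V|$ and $b(V)$.

**Claim 2.1.** *The kernel property, together with its oracle, is preserved by:*

1. *contracting an independent set of points;*
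2. *imposing an integral upper bound $x\le u$ on the nodes, where $u\geq0$;*
3. *replacing $b(X)$ by $b(X)+t(X\cap V)$, where $t\ge0$ is integral.*

**Proof.** Part 1 is immediate. Let $w$ be a double circuit with at least three classes in a contraction of the new polymatroid.

In Part 2, every node of the support lies in a circuit involving at least two nodes. Hence $w\le u$, and $w$ is also a double circuit without the bound. Its kernel remains a kernel when the bound is imposed.

In Part 3, a vector $x$ is independent in the new polymatroid precisely if $(x-t)^+$ is independent in the old one. Therefore $w>t$ on the support of $w$. The vector $(w-t)^+$ is a double circuit of the old polymatroid with the same classes, and corresponding circuits span the same points. ∎

The polymatroid in Part 3 is denoted by $b+t$. Its bases are those of $b$ translated by $t$.

A **$\nu$-matching** is an even independent vector $x$ on $V$ with $x(V)=2\nu$. Let $\nu(b)$ be the largest possible $\nu$. Extending a matching to a base, and rounding a base down to a matching, shows that

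$$\min\{|\mathrm{odd}(y)|: y\text{ is a base}\}=b(V)-2\nu(b). \tag{2.1}$$

**Claim 2.2.** *For an independent set $Z$ of points and a partition $\mathcal P$ of $V$,*

$$\nu(b)\le |Z|+\sum_{U\in\mathcal P}\left\lfloor \frac{(b/Z)(U)}{2}\right\rfloor. \tag{2.2}$$

**Proof.** Let $x$ be a matching. Extend $Z$ to a maximal independent subvector of $x+\chi_Z$. At most $|Z|$ copies of nodes are left out. So deleting at most $|Z|$ pairs from $x$ gives a matching of $b/Z$, whose value on each $U$ is even and at most $(b/Z)(U)$. ∎

## 3 A polymatroid for $k$-edge-connected orientations

Throughout this section $G$ is $2k$-edge-connected.

### 3.1 A matroid on subspaces

Let $W_0$ be the quotient of $\mathrm{GF}(2)^E$ by the cut space of $G$, and put $W=W_0^k$. For $A\subseteq E$, let $W_A$ be the $k$-th power of the subspace of $W_0$ spanned by the unit vectors of $A$. If $c(A)$ is the number of components of $G-A$, then

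$$\dim W_A=k\,(|A|-c(A)+1). \tag{3.1}$$

For a subspace $F$ of $W$, define

$$\psi(F,A)=\dim(F+W_A)-(k-1)|A|,\qquad \sigma(F)=\min_{A\subseteq E}\psi(F,A).$$

The modularity of dimension gives

$$\psi(F,A)+\psi(F',A')\ge\psi(F\cap F',A\cap A')+\psi(F+F',A\cup A'). \tag{3.2}$$

Hence $\sigma$ is non-decreasing and submodular, and $\psi(F,\cdot)$ has a unique smallest minimizer $A(F)$. Applying (3.2) to $(F,A(F))$ and $(F',A(F'))$ yields

$$F\subseteq F'\ \Longrightarrow\ A(F)\subseteq A(F'). \tag{3.3}$$

Take infinitely many copies of every subspace of $W$. For a finite set $J$ of copies, let $\langle J\rangle$ be the sum of the corresponding subspaces. Call $I$ independent if

$$\sigma(\langle J\rangle)\ge |J|+k\quad\text{for every non-empty }J\subseteq I. \tag{3.4}$$

By Edmonds' theorem on matroids induced by submodular functions [3], this defines a matroid $\mathcal M$. A circuit $C$ with at least two elements satisfies

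$$\sigma(\langle C\rangle)=|C|-1+k. \tag{3.5}$$

The function $\psi(\langle J\rangle,A)-|J|$ is submodular in the pair $(J,A)$ and is evaluated by binary linear algebra. So submodular function minimization [21, Chapter 45] tests independence, and computes $A(F)$, in polynomial time.

### 3.2 Orientations as bases

For $X\subseteq V$ put $F_X=W_{E(X)}$, so that $F_X=\sum_{v\in X}F_v$. Define a polymatroid $b_0$ as follows. Its points are the elements of $\mathcal M$. A vector $x$ with $x\le1$ on the points is independent if its points, together with $x(v)$ further copies of $F_v$ for each node $v$, are independent in $\mathcal M$.

**Theorem 3.1.** *The bases of $b_0$ are exactly the vectors $m-k\chi_V$, where $m$ is the in-degree vector of a $k$-edge-connected orientation of $G$.*

**Proof.** Let $X\subseteq V$ be non-empty. In the definition of $\sigma(F_X)$ we may assume $A\supseteq E(X)$, because adding these edges to $A$ does not increase $\psi$. The components of $G-A$ are then the nodes of $X$ and some sets $Y_1,\dots,Y_r$ partitioning $V-X$.

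Put $y=m-k\chi_V$. By (3.1), the inequality $\psi(F_X,A)\ge y(X)+k$ is equivalent to

$$m(X)+kr\le|A|. \tag{3.6}$$

Suppose that $m$ comes from a $k$-edge-connected orientation. The arcs with head in $X$ and the arcs entering the sets $Y_j$ are distinct members of $A$. This proves (3.6), so $y$ is independent.

Taking $A=E$ in the definition of $\sigma$ shows that every independent vector on $V$ has component-sum at most $|E|-k|V|$. Hence $y$ is a base. By Nash-Williams' theorem, $b_0(V)=|E|-k|V|$.

Conversely, let $y$ be a base, so that $m(V)=|E|$. Let $Y$ be a non-empty proper subset of $V$, and put $X=V-Y$.

If $y(X)>0$, then independence gives (3.6) with $A=E(X)$ and $r\ge1$. Thus $m(X)+k\le|E(X)|$. If $y(X)=0$, the same inequality holds, since $2k$-edge-connectivity gives $|E(X)|\ge k|X|+k$.

In both cases $m(Y)\ge i(Y)+k$. By Hakimi's theorem [9], a vector with $m(V)=|E|$ and $m(Y)\ge i(Y)$ for all $Y$ is the in-degree vector of an orientation. In that orientation $m(Y)-i(Y)\ge k$ arcs enter $Y$. ∎

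### 3.3 Kernels

**Theorem 3.2.** *The polymatroid $b_0$ has the kernel property, and kernels can be computed in polynomial time.*

**Proof.** We work in $\mathcal M$. Let $Z$ be independent, and let $C_1,\dots,C_d$, $d\ge3$, be the circuits of a double circuit of $\mathcal M/Z$.

Each $C_i$ extends to a unique circuit $C_i'\subseteq C_i\cup Z$ of $\mathcal M$. These circuits lie in a set of nullity two. By (M4), any two of them have the same union $D$, and the sets $D_i=D-C_i'$ are non-empty and pairwise disjoint. Put $Z'=\bigcap_i C_i'$. Then

$$Z'\subseteq Z,\qquad |Z'|=|D|-\sum_i|D_i|.$$

Define

$$A_i=A(\langle C_i'\rangle),\qquad F_i=\langle C_i'\rangle+W_{A_i},\qquad K=\bigcap_iF_i .$$

We show that any new copy $p$ of $K$ is a kernel.

*The sets $A_i$.* For $i\ne j$, the set $C_i'\cap C_j'$ is independent, and it is non-empty because $d\ge3$. The set $D$ has rank $|D|-2$. Therefore (3.2), (3.4) and (3.5) give

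$$
\begin{aligned}
|C_i'|+|C_j'|-2+2k
&\ge \sigma(\langle C_i'\cap C_j'\rangle)+\psi(\langle D\rangle,A_i\cup A_j)\\
&\ge \sigma(\langle C_i'\cap C_j'\rangle)+\sigma(\langle D\rangle)\\
&\ge |C_i'\cap C_j'|+k+|D|-2+k .
\end{aligned}
$$

The two ends are equal. Hence $\sigma(\langle D\rangle)=|D|-2+k$, and $A_i\cup A_j$ is a minimizer for $\langle D\rangle$. By (3.3), $A_i\cup A_j$ equals the smallest minimizer $A^*=A(\langle D\rangle)$. Thus the sets $A^*-A_i$ are pairwise disjoint. Put $A_0=\bigcap_iA_i$.

*The value of $\sigma(K)$.* The space $F^*=\langle D\rangle+W_{A^*}$ has dimension $|D|-2+k+(k-1)|A^*|$. It contains $F_i$ with codimension $|D_i|-1+(k-1)|A^*-A_i|$. Subtracting these codimensions, we obtain

$$\dim K\ge |Z'|+d-2+k+(k-1)|A_0|.$$

We have $\psi(F_i,A_i)=\sigma(\langle C_i'\rangle)\le\sigma(F_i)$. So $A_i$ is a minimizer for $F_i$, and $\sigma(F_i)=|C_i'|-1+k$. By (3.3), $A(K)\subseteq A_0$. Consequently

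$$\sigma(K)\ge\dim K-(k-1)|A_0|\ge|Z'|+1+k. \tag{3.7}$$

*The point $p$ is spanned by every circuit.* Choose $c_i\in C_i$. The set $C_i'-c_i+p$ spans a subspace of $F_i$, so it violates (3.4). Hence $p$ is spanned by $C_i'-c_i$.

*The point $p$ is not spanned by $Z$.* Suppose that it is. The set $(C_i'-c_i)\cup Z$ is independent, so adding $p$ creates a unique circuit. This circuit lies both in $Z+p$ and in $C_i'+p$. As this holds for every $i$, the point $p$ is spanned by $Z'$.

By symmetry, $Z'$ then spans every new copy of $K$. But (3.7) shows that $|Z'|+1$ copies of $K$ are independent, a contradiction.

The circuits $C_i'$, the sets $A_i$ and the subspace $K$ are all computable in polynomial time. ∎

Every point is described by a subspace of the fixed space $W$ and a copy number. Repeated kernel computations therefore cause no growth in the size of the subspace descriptions.

## 4 Matchings when every node can be exposed

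### 4.1 Pivots

A **$\nu$-flower** is an even vector $w$ on $V$ of nullity one with $w(V)=2\nu+2$. Its **core** is the support of its circuit. For every $u$ in the core, $w-2\chi_u$ is a $\nu$-matching exposing $u$.

Let a $\nu$-matching $x$ expose a node $v$. Either $x+2\chi_v$ is a $(\nu+1)$-matching, or it is a flower whose core $C(x,v)$ contains $v$. In the second case, replacing $x$ by $x+2\chi_v-2\chi_u$ with $u\in C(x,v)$ is a **pivot at $v$**.

**Claim 4.1.** *Suppose that $x+2\chi_v$ is a flower.*

1. *If $y$ is a matching with $y(v)>x(v)$, then some $u\in C(x,v)$ has $x(u)>y(u)$.*
2. *If $x+\chi_v+\chi_s$ is independent, then $s$ remains exposed after any pivot at $v$.*

**Proof.** If Part 1 failed, $y$ would contain the circuit of the flower. For Part 2, the vector $x+2\chi_v+\chi_s$ has nullity one, and the pivot destroys its only circuit. ∎

The pivot in Part 1 brings $x$ closer to $y$. We call it a pivot **toward $y$**.

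A **system of witnesses** consists of a $\nu$-matching exposing $v$ for each node $v$.

### 4.2 Transferring an improvement

**Lemma 4.2.** *Suppose that a system of witnesses and a $\nu$-matching $x$ are given. Let $z$ be a matching supported on $U\subseteq V$, and let $Y$ be a set of points, where $Y=\emptyset$ or $U=V$. Assume that*

$$z+\chi_Y\text{ is independent},\qquad z(U)+2|Y|>x(U). \tag{4.1}$$

*Then one of the following can be found in polynomial time:*

* *(a) a $(\nu+1)$-matching;*
* *(b) a $\nu$-flower whose core meets both $U$ and $V-U$;*
* *(c) a $\nu$-matching exposing a point of $Y$.*

**Proof.** We modify $x$, $z$ and $Y$ while keeping (4.1), and stop as soon as (a), (b) or (c) is encountered. So we may assume that $Y\subseteq\mathrm{sp}(x)$ at all times, and that every core we meet lies in $U$ or in $V-U$. In particular, $x(U)$ never changes.

If $z=x$ on $U$, then (4.1) forces $Y\neq\emptyset$ and $U=V$, and we have (c). Otherwise we use the potential

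$$\Phi=|Y|+\sum_{v\in U}|z(v)-x(v)|.$$

*Case 1: $x$ exposes some $v\in U$ with $z(v)>x(v)$.* Pivot $x$ at $v$ toward $z$. This decreases $\Phi$.

*Case 2: Case 1 does not apply, and $x$ exposes some $v\in U$ with $z(v)<x(v)$.* Now $z+\chi_Y\le x$ outside $\mathrm{sp}(x)$. By (M3), we may add $2\chi_v$ to $z$. This decreases $\Phi$.

*Case 3: $z=x$ on $U-\mathrm{sp}(x)$.* Choose $e\in U$ with $z(e)\ne x(e)$, and let $x'$ be the witness exposing $e$. We keep $e$ and $x'$ until $\Phi$ next decreases.

Since $x$ spans $e$, applying (M1) to $x$ and $x'+\chi_e$ gives a node $v$ exposed by $x$ with $x'(v)>x(v)$. Put $C=C(x,v)$. If $C\cap U=\emptyset$, pivot $x$ at $v$ toward $x'$.

Suppose now that $C\subseteq U$. Then $z(v)=x(v)$, and $z+\chi_Y+\chi_v$ is independent by (M3).

If $z=x$ on $C$, then the only circuit of $z+\chi_Y+2\chi_v$ is that of $x+2\chi_v$. Pivot $x$ toward $x'$ and make the same change in $z$.

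In these two subcases, $z-x$ is unchanged on $U$ and $x$ gets closer to $x'$.

It remains to treat $z\ne x$ on $C$. Some $u\in C$ has $z(u)<x(u)$. Otherwise $z+\chi_v$ would contain $x+\chi_v$ on $C$ together with an extra copy of a node of $C$, and it would be dependent by (M2). Note that $u\neq v$.

Add $2\chi_v$ to $z$. If $z+\chi_Y$ is now dependent, its unique circuit is not contained in $x+2\chi_v$, since the circuit of that flower needs $x(u)$ copies of $u$. Hence the support of the new circuit has an element $s\ne v$ with $(z+\chi_Y)(s)>x(s)$. Delete $s$ from $Y$ if it is a point, and subtract $2\chi_s$ from $z$ if it is a node.

Finally, replace $x$ by $x+2\chi_v-2\chi_u$. Condition (4.1) is preserved and $\Phi$ decreases.

Thus each step either decreases $\Phi$, or keeps $\Phi$ and decreases the distance between $x$ and $x'$. Both quantities are polynomially bounded. ∎

### 4.3 Finding and using a double circuit

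In the next two lemmas, all matchings and flowers are supported on a fixed set $U\subseteq V$.

**Lemma 4.3.** *Let $x$ be a $\mu$-matching, and assume $b(U)\ge2\mu+2$. Suppose that we are given $\mu$-flowers whose cores form a connected hypergraph on $U$ (none are needed if $|U|=1$). Then one can find, in polynomial time, either a $(\mu+1)$-matching or an even vector $w$ such that:*

* *$w(U)=2\mu+4$ and $w$ has nullity two;*
* *$w$ contains a double circuit with at least three classes.*

**Proof.** We stop whenever a $(\mu+1)$-matching appears. Since $b(U)\ge2\mu+2$, there are $u,v\in U$ for which $x+\chi_u+\chi_v$ is independent. If $u=v$, we are done.

*Bringing $u$ and $v$ into one core.* Suppose that a shortest chain of intersecting cores from $u$ to $v$ has at least two members. Let $t$ lie in the first two. One of the given flowers yields a $\mu$-matching $x'$ exposing $t$.

By (M1), there is a node $a$ such that $x'+\chi_t+\chi_a$ is independent and either $a\in\{u,v\}$ or $x(a)>x'(a)$. In the second case, pivot $x'$ at $a$ toward $x$. The node $t$ stays exposed by Claim 4.1, and we repeat.

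Eventually $a\in\{u,v\}$. Replace $(x,u,v)$ by $(x',t,a)$. The new pair is joined by a shorter chain. We may therefore assume that $u$ and $v$ lie in the core $C$ of a flower $w_0$.

*Producing the double circuit.* The independent vector $w_0-\chi_u$ spans every node of $C$. By (M1), it exposes a node $a\notin C$ with $x(a)>w_0(a)$. Put $w=w_0+2\chi_a$.

If $w$ has nullity one, then $w-2\chi_u$ is a $(\mu+1)$-matching. Otherwise $w$ has nullity two. By (M5), we either obtain a $(\mu+1)$-matching or find a double circuit in $w$. We are done if it has at least three classes.

If it has two classes, they are $C$ and a disjoint set $C'$, and each supports a circuit. Since $x$ is independent, some $a'\in C'$ has $w(a')>x(a')$. Here $a'\ne a$. The vector $w-2\chi_{a'}$ is a flower with core $C$ that is closer to $x$ than $w_0$ was. Repeat with this flower. ∎

**Lemma 4.4.** *Let $w$ be as in Lemma 4.3, and let $p$ be a kernel of its double circuit. From a $\mu$-matching $x$ exposing $p$, a $(\mu+1)$-matching can be found in polynomial time.*

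**Proof.** The rank of $w$ is $2\mu+2$. By (M1), there is a node $v$ with $w(v)>x(v)$ for which $x+\chi_p+\chi_v$ is independent. We are done if $x+2\chi_v$ is independent.

Otherwise, the circuit of $x+2\chi_v$ does not span $p$, so it is not contained in $w$. Hence some $u\in C(x,v)$ has $x(u)>w(u)$. The corresponding pivot brings $x$ closer to $w$ and keeps $p$ exposed. Repeat. ∎

### 4.4 The algorithm

**Theorem 4.5.** *Let $b$ have the kernel property, and let a system of witnesses consisting of $\nu$-matchings be given. In polynomial time, one can find either a $(\nu+1)$-matching or a pair $(Z,\mathcal P)$ for which the right-hand side of (2.2) equals $\nu$.*

**Proof.** We maintain a list $\mathcal L$ of $\nu$-matchings and an independent set $Z$ of points spanned by every member of $\mathcal L$. Initially $\mathcal L$ consists of the witnesses and $Z=\emptyset$.

A **phase** works in $b'=b/Z$, with $\nu'=\nu-|Z|$. It is **successful** if it finds a matching $z$ of $b'$ with $z(V)>2\nu'$. If $\nu'<0$, take $z=0$.

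Otherwise, delete pairs from each $x\in\mathcal L$, as in Claim 2.2, to obtain a $\nu'$-matching $x^Z$ of $b'$. Since $x$ spans $Z$, every element exposed by $x$ in $b$ is exposed by $x^Z$ in $b'$. In particular, we have a system of witnesses for $b'$. Fix one of these matchings and call it $x_0$.

The phase maintains a partition $\mathcal P$ of $V$, initially into singletons, and a collection of recorded $\nu'$-flowers of $b'$. The parts of $\mathcal P$ are the components of the hypergraph formed by the recorded cores.

If $b'(U)\le x_0(U)+1$ for every $U\in\mathcal P$, then

$$|Z|+\sum_{U\in\mathcal P}\lfloor b'(U)/2\rfloor=|Z|+\nu'=\nu,$$

and the algorithm terminates. Otherwise choose a part $U$ with $b'(U)\ge x_0(U)+2$, and put $\mu=x_0(U)/2$. We look for an input to Lemma 4.2 in $b'$, with this $U$ and with $Y=\emptyset$.

Consider the matchings $x^Z$ and one $\nu'$-matching from each recorded flower. If two of them have different values on $U$, we already have such an input: restrict the one with the larger value to $U$.

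If they all have the same value, the recorded flowers with core in $U$ restrict to $\mu$-flowers on $U$. Apply Lemma 4.3 in $b'$. If it returns a $(\mu+1)$-matching on $U$, we again have the required input. If it returns a double circuit, compute a kernel $p$ and distinguish two cases.

* If every member of $\mathcal L$ spans $p$ in $b$, add $p$ to $Z$ and start a new phase.
* If some $x\in\mathcal L$ exposes $p$, then the restriction of $x^Z$ to $U$ exposes $p$ in $b'$. Lemma 4.4 gives a $(\mu+1)$-matching on $U$, which is the required input.

Lemma 4.2 now either makes the phase successful or returns a flower whose core meets both $U$ and $V-U$. In the latter case, record the flower, merge the parts met by its core, and continue. A phase has fewer than $|V|$ merges.

After a successful phase, apply Lemma 4.2 in $b$ to $z$, with $U=V$ and $Y=Z$. We obtain either a $(\nu+1)$-matching or a $\nu$-matching exposing a point of $Z$. In the second case, add this matching to $\mathcal L$, reset $Z=\emptyset$, and start a new phase.

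To bound the number of phases, let $Q$ be the set of points spanned by every member of $\mathcal L$. Its rank is at most $2\nu$. Each matching added to $\mathcal L$ spans the new $Q$ but exposes a point of the old $Q$, so the rank of $Q$ drops. Thus $\mathcal L$ grows at most $2\nu$ times. Between two such events, $Z$ grows at most $2\nu$ times. ∎

## 5 The general case

### 5.1 Exchanging parities

The next lemma is a constructive form of a familiar link between jump systems and delta-matroids (compare [1]). It holds for every M-convex set.

**Lemma 5.1.** *Let $y,y'$ be bases.*

1. *For $s\in\mathrm{odd}(y-y')$, one can find in polynomial time a node $t\in\mathrm{odd}(y-y')-s$ and a base with odd set $\mathrm{odd}(y)\triangle\{s,t\}$.*
2. *If $|\mathrm{odd}(y')|<|\mathrm{odd}(y)|$, one can find in polynomial time a base whose odd set is $\mathrm{odd}(y)$ with two elements removed.*

**Proof.** For Part 1, start with $u=s$. The current base differs from $y'$ at $u$ by an odd number. By the exchange property of M-convex sets, there is a node $u'\ne u$ such that one unit can be moved between $u$ and $u'$, bringing both components closer to $y'$.

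If the difference at $u'$ was odd before this move, stop with $t=u'$. Otherwise continue with $u=u'$. Each intermediate node has its parity changed twice, and the distance from $y'$ decreases at every move. This proves Part 1.

For Part 2, as long as there is an $s\in\mathrm{odd}(y')-\mathrm{odd}(y)$, apply Part 1 to move $y'$ toward $y$. This does not increase $|\mathrm{odd}(y')|$, and it shrinks $\mathrm{odd}(y-y')$. We end with $\mathrm{odd}(y')\subsetneq\mathrm{odd}(y)$. Now apply Part 1 once, moving $y$ toward $y'$. ∎

### 5.2 Min-max theorem and algorithm

**Theorem 5.2.** *If $b$ has the kernel property, then equality holds in (2.2) for some $(Z,\mathcal P)$. Such a pair, and a base with the fewest odd components, can be found in polynomial time.*

**Proof.** Let $y$ be the current base. Put $O=\mathrm{odd}(y)$ and $\nu=(b(V)-|O|)/2$. If $O=\emptyset$, take $Z=\emptyset$ and $\mathcal P=\{V\}$.

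Otherwise we maintain a graph $\Gamma$ on $V$, initially without edges. With each edge $st$ we store a base $y_{st}$ whose odd set is $O\triangle\{s,t\}$. If an edge has both ends in $O$, replace $y$ by $y_{st}$ and start again with an empty graph. This happens at most $|V|/2$ times.

So suppose that $O$ is stable in $\Gamma$. Extend it to an inclusionwise maximal stable set $I$, and consider

$$b^I=b+\chi_{I-O}.$$

This polymatroid has the kernel property by Claim 2.1, and $b^I(V)=2\nu+|I|$.

The base $y+\chi_{I-O}$ of $b^I$ has odd set $I$. Every $t\notin I$ has a neighbour $s\in I$, and the base $y_{st}+\chi_{I-O}$ has odd set $I-s+t$. Rounding these bases down to even vectors gives $\nu$-matchings of $b^I$, each exposing the nodes of the corresponding odd set. They form a system of witnesses, so Theorem 4.5 applies to $b^I$.

Suppose that it returns a pair $(Z,\mathcal P)$. Since $b/Z\le b^I/Z$, the right-hand side of (2.2) for $b$ is at most $\nu$. Hence $y$ and $(Z,\mathcal P)$ are optimal.

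Suppose instead that it returns a $(\nu+1)$-matching. Extend this to a base of $b^I$, which has fewer than $|I|$ odd components. Lemma 5.1 gives a base of $b^I$ with odd set $I-\{s,t\}$ for some $s,t\in I$. Subtracting $\chi_{I-O}$ yields a base of $b$ with odd set $O\triangle\{s,t\}$.

As $I$ was stable, $st$ is a new edge of $\Gamma$. Add it and repeat. There are at most $\binom{|V|}{2}$ such rounds for each choice of $y$. ∎

### 5.3 Orientations with prescribed parities

We may assume that $G$ is $2k$-edge-connected and that $k\le f\le g\le|E|$. Let $Z_0$ consist of $f(v)-k$ points that are copies of $F_v$, for each node $v$.

By Theorem 3.1, a $k$-edge-connected orientation within the bounds exists precisely if both of the following hold:

* $Z_0$ is independent;
* the polymatroid $b_1$ obtained from $b_0/Z_0$ by imposing the upper bound $g-f$ satisfies $b_1(V)=|E|-f(V)$.

These conditions can be tested in polynomial time. Assume that they hold. Choose $t(v)\in\{0,1\}$ with $t(v)\equiv f(v)+\chi_T(v)\pmod2$, and put $b=b_1+t$.

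The bases of $b$ are the vectors $m-f+t$, where $m$ ranges over the in-degree vectors of the admissible orientations. Such a base is odd at $v$ exactly when $v$ is wrong.

**Theorem 5.3.** *Among the $k$-edge-connected orientations with in-degrees between $f$ and $g$, the minimum number of wrong nodes equals*

$$\max\left\{\,b(V)-2|Z|-2\sum_{U\in\mathcal P}\left\lfloor\frac{(b/Z)(U)}2\right\rfloor\,\right\},$$

*where $Z$ ranges over the sets of points independent in $b$ and $\mathcal P$ ranges over the partitions of $V$. Both optima can be computed in deterministic polynomial time.*

**Proof.** By Theorem 3.2 and Claim 2.1, $b$ has the kernel property, and both oracles run in polynomial time. Moreover, $b(V)\le|E|+|V|$. Apply Theorem 5.2 and (2.1). An orientation with the resulting in-degree vector is found by one maximum flow computation. ∎

This proves Theorem 1.1. The certificate found consists of a partition and polynomially many binary subspaces, and its value can be checked in polynomial time.

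**Example 5.1.** Let $G=K_4$, $k=1$, $f\equiv1$, $g\equiv3$ and $T=V$. The space $W$ has dimension three, and the subspaces $F_v$ are four distinct planes. Hence $b(v)=1$ and $b(V)=2$. With $Z=\emptyset$ and the partition into singletons, the expression in Theorem 5.3 equals $2$. Indeed, every strong orientation of $K_4$ has in-degrees $2,2,1,1$ in some order.

Varying a uniform upper bound $g$ gives the first step of decreasing minimization.

**Corollary 5.4.** *A $k$-edge-connected $T$-odd orientation whose largest in-degree is minimum can be found in deterministic polynomial time, whenever such an orientation exists.* ∎

## 6 Decreasingly minimal orientations with prescribed parities

An in-degree vector is **dec-min** in a family if its components, sorted in decreasing order, are lexicographically smallest. With randomization, we can carry out the whole decreasing minimization. We use three published results.

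* **Rado's theorem for subspaces** (see [13]). The largest rank obtainable by choosing $x(v)$ vectors from each subspace $R_v$ is $\min_X\{\dim R_X+x(V-X)\}$, where $R_X=\sum_{v\in X}R_v$. Generic choices attain it.
* **Lovász's hyperplane theorem** [13]. If the $R_v$ are non-zero and $H$ is a generic hyperplane, then $\dim\sum_{v\in X}(R_v\cap H)$ is the minimum of $\sum_i(\dim R_{X_i}-1)$ over the partitions $\{X_i\}$ of $X$.
* **The Iwata–Kobayashi algorithm** [10]. Given a matrix over a finite field whose columns are grouped into weighted pairs, a minimum-weight column basis consisting of pairs can be found in polynomial time, if one exists.

**Theorem 6.1.** *Suppose that $G$ has a $k$-edge-connected $T$-odd orientation. Let $\varphi_v$, $v\in V$, be convex functions on the integers, given by their relevant values. A randomized polynomial algorithm finds, with probability at least $1/2$, such an orientation minimizing $\sum_v\varphi_v(m(v))$, where $m$ is the in-degree vector.*

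*In particular, this applies to minimizing the square-sum and to finding a dec-min orientation.*

**Proof.** Fix an optimal $m^*$ and put $y^*=m^*-k\chi_V$. We work over a finite extension of $\mathrm{GF}(2)$. Call a family of subspaces $(R_v)_{v\in V}$ **$j$-good** if

$$y^*(X)+j\le\dim R_X\le\sigma(F_X)-k+j\qquad(\emptyset\ne X\subseteq V). \tag{6.1}$$

By Rado's theorem, the left-hand inequalities amount to $|V|$ conditions. For each node $u$, one can choose $(y^*+j\chi_u)(v)$ vectors from each $R_v$ so that all are linearly independent.

*A $k$-good family.* Let $L$ be spanned by $k-1$ random vectors from each $W_{\{e\}}$, and put $R_v=(F_v+L)/L$. For generic vectors, Rado's theorem gives

$$\dim(F+L)=\sigma(F)+(k-1)|E|$$

for every subspace $F$ of $W$. Also $\sigma(0)=0$, by (3.1) and $2k$-edge-connectivity. So the generic family has $\dim R_X=\sigma(F_X)$, and it is $k$-good by (3.6).

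For a particular choice, the right-hand inequalities hold whenever $\dim L=(k-1)|E|$. That condition and the left-hand inequalities follow from the non-vanishing of $|V|$ non-zero determinants in the random coefficients.

*From $j$-good to $(j-1)$-good.* Intersect every $R_v$ with the null space $H$ of a random linear form $h$. If $H$ contains no $R_v$, the right-hand inequalities of (6.1) hold for $j-1$. For generic $h$, the left-hand ones hold by Lovász's theorem.

The space $R_v\cap H$ is spanned by the vectors $h(a)a'-h(a')a$ with $a,a'\in R_v$. Hence it again suffices that $O(|V|)$ non-zero polynomials in $h$ do not vanish. After $k$ steps we have a $0$-good family.

*Weighted parity.* Let $t(v)\in\{0,1\}$ satisfy $t(v)\equiv k+\chi_T(v)\pmod2$, and add $t(v)$ private dimensions to $R_v$. Draw $|E|$ random pairs of vectors from each resulting space. Give the $j$-th pair of $v$ the weight

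$$\varphi_v(k-t(v)+2j)-\varphi_v(k-t(v)+2j-2).$$

Provided one more non-zero determinant does not vanish, the first $(y^*(v)+t(v))/2$ pairs of each node together form a basis.

Conversely, consider a basis consisting of pairs, with $x(v)$ vectors at node $v$. The right-hand inequalities of (6.1) show that $(x-t)^+$ is independent in $b_0$. Its component-sum is at least $y^*(V)=b_0(V)$, so $x\geq t$ and $x-t$ is a base. By Theorem 3.1, $m=x-t+k\chi_V$ is the in-degree vector of a $k$-edge-connected $T$-odd orientation.

By convexity, the weight of this basis is at least $\sum_v\varphi_v(m(v))$ minus a fixed constant. Equality holds when the first pairs are used at each node. Thus a minimum-weight basis of pairs gives an optimal orientation.

We have used polynomially many polynomials, each of degree at most $\dim W+|V|$. By the Schwartz–Zippel lemma, applied stage by stage, a field of polynomial size makes the total failure probability at most $1/2$.

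Finally, for decreasing minimization take $\varphi_v(\ell)=(|V|+1)^\ell$. ∎

## 7 Conclusion

Prescribing the parities of the in-degrees keeps the $k$-edge-connected orientation problem polynomially solvable, even with in-degree bounds. Theorem 5.2 is not specific to orientations. It applies to every M-convex set that can be embedded in a polymatroid with computable kernels.

Two questions remain. The certificate in Theorem 5.3 uses binary subspaces, and it would be interesting to express it through cuts and partitions alone. Also, our deterministic algorithm minimizes only the largest in-degree, while the full dec-min problem is solved with randomization. A weighted version of Theorem 5.2 would remove this difference.
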